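\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Tur\'an--Nazarov Inequality in the Complex Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the set on which a sum of $k$ complex exponentials is small. Nazarov bounded the measure of this set on any line, uniformly in the frequencies. For polynomials, Cartan's lemma gives more: the whole set can be covered by discs of small total radius. We prove a common generalization. After removing discs of total radius $\delta$ from the unit disc, cancellation among $k$ exponentials with arbitrary complex exponents costs at most a factor $(C/\delta)^{k-1}$, where $C$ is absolute. The power $k-1$ is optimal, and the sum of the radii cannot be replaced by the sum of any smaller power of them.

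The Tur\'an--Nazarov inequality therefore holds on every continuum and on every plane set of positive length. For a polynomial with $k$ terms, we obtain a lower bound that is independent of the degree and holds along the whole of most rays.
\end{abstract}

\section{Introduction}

Two classical lemmas say that a function described by $k$ parameters is rarely much smaller than its natural size. The first is due to Cartan~\cite{Car}. If $p$ is a polynomial of degree $k-1$, then $|p(z)|\ge(\delta/C)^{k-1}\max_{|w|\le1}|p(w)|$ at every point of the unit disc, apart from a union of discs whose radii add up to $\delta$.

The second concerns exponential sums $p(z)=\sum_{j=1}^k c_je^{\lambda_jz}$. Extending a lemma of Tur\'an~\cite{Tur} from intervals to measurable sets, Nazarov~\cite{Naz} proved that
\begin{equation}\label{eq:naz}
\sup_I|p|\le e^{|I|\max_j|\Re\lambda_j|}\Big(\frac{C|I|}{|E|}\Big)^{k-1}\sup_E|p|
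\end{equation}
for every real interval $I$ and every $E\subset I$ of positive measure. The strength of~\eqref{eq:naz} is that the frequencies $\Im\lambda_j$ do not appear in it.

Each lemma has an advantage over the other. Nazarov allows arbitrary exponents, but treats one line at a time. Integrating over lines bounds only the \emph{area} of the exceptional set, and a set of small area can still contain a long curve. Cartan's discs cannot contain a long curve, and most lines miss them entirely. Can we have both advantages?

We say that $p\not\equiv0$ is an \emph{exponential polynomial of order $k$ with exponents $\lambda_1,\dots,\lambda_k$} if $\prod_{j=1}^k(\partial-\lambda_j)$ is the monic constant-coefficient operator of least order that annihilates it. Here $\partial=d/dz$, and exponents may repeat. This class contains both sums of $k$ exponentials and polynomials of degree $k-1$. In moving from $z$ to $z+\zeta$, a single exponential can grow by $e^{h(\zeta)}$, where
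\[
h(\zeta):=\max_j\Re(\lambda_j\zeta).
\]
This factor plays the role of the first factor in~\eqref{eq:naz}. We measure plane sets by their one-dimensional Hausdorff content
\[
\HH(X):=\inf\Big\{\sum_i r_i \;\Big|\; X\subset\bigcup_i B(a_i,r_i)\Big\}.
\]

\begin{question}\label{q}
Let $p$ have order $k$ and arbitrary complex exponents. Is there a set of content at most $\delta$ such that, for all $z$ in the unit disc outside this set and all $w$ in the unit disc,
\[
|p(w)|\le (C/\delta)^{k-1}\,e^{h(w-z)}\,|p(z)|\,?
\]
\end{question}

We have not found this question stated in print, and neither classical proof answers it. Cartan's estimate extends to analytic functions (see, e.g.,~\cite{Bru}), but its exponent is then at least the number of zeros. For exponential sums this gives the exponent $O(k+\max_j|\lambda_j|)$, which is unbounded already for $k=2$.

Nazarov's proof meets two other obstacles. It removes the exponents one at a time by applying $\partial-\lambda_j$, and pays for each removal with the weak type inequality for a logarithmic derivative on a line. For Hausdorff content that inequality is false. Anderson and Eiderman~\cite{AE} showed that for polynomials $P$ of degree $N$, the largest possible content of $\{|P'/P|>t\}$ has order $N\sqrt{\log N}/t$. Moreover, the order of removal depends on which terms of $p$ are dominant. In the plane this changes from point to point, and a union bound over the $k$ possibilities would turn $C^k$ into $k^k$.

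Our main result is that the answer is nevertheless yes.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $p$ be an exponential polynomial of order $k$, let $B$ be a closed disc of radius $R$, and let $0<\delta\le1$. Then there is a set $X$ with $\HH(X)\le\delta R$ such that
\[
|p(z+\zeta)|\le (C/\delta)^{k-1}\,e^{h(\zeta)}\,|p(z)|\qquad\text{for all } z\in B\setminus X \text{ and } |\zeta|\le 2R.
\]
If the exponents are real, the same holds with $B$ replaced by the infinite strip $|\Im z|\le R$.
\end{theorem}

Neither the power $k-1$ nor the dimension of the content can be lowered; see Appendix~\ref{app}. Taking $\delta=\HH(E)/2R$ gives a statement in the form of~\eqref{eq:naz}.

\begin{corollary}\label{cor:sets}
For every subset $E$ of the disc $B$ with $\HH(E)>0$ and every $w\in B$,
\[
|p(w)|\le\Big(\frac{2CR}{\HH(E)}\Big)^{k-1}\sup_{z\in E}\,e^{h(w-z)}|p(z)|.
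\]
\end{corollary}

A subset of a line has $\HH(E)=|E|/2$, so this contains~\eqref{eq:naz}. A continuum has content at least half its diameter, so the corollary also gives Tur\'an's lemma on arbitrary curves, rectifiable or not. It applies as well to sets of positive length and zero analytic capacity, such as the four-corner Cantor set.

\paragraph{Application to lacunary polynomials and series}
Write $M(r,P)=\max_{|z|=r}|P(z)|$. The \emph{logarithmic content} of $E\subset\C\setminus\{0\}$ is the content of $\{z: |\Im z|\le\pi,\ e^z\in E\}$.

\begin{theorem}\label{thm:poly}
There is an absolute constant $C$ such that for any polynomial $P$ with $k$ nonzero terms and any $0<\delta\le1$, the set of $z\neq0$ where
\[
|P(z)|<(\delta/C)^{k-1}M(|z|,P)
\]
has logarithmic content at most $\delta$. In particular, outside a set of directions $\theta$ of measure at most $2\delta$,
\[
|P(re^{i\theta})|\ge(\delta/C)^{k-1}M(r,P)\qquad\text{for \emph{all} } r>0.
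\]
\end{theorem}

For a single radius the last inequality follows from~\eqref{eq:naz}, with a set of directions that depends on the radius. Theorem~\ref{thm:poly} shows that one set serves for all radii, at no cost in the degree.

For an entire function $f=\sum_n a_nz^{m_n}$ with Fej\'er gaps, meaning $\sum_{m_n>0}1/m_n<\infty$, Murai~\cite{Mur} proved that $\log|f|$ is close to $\log M(r,f)$ on most of the circle $|z|=r$, for most $r$; see also~\cite{HR}. We get a bound for all the circles in a doubling range of $\log M$ together.

\begin{theorem}\label{thm:gap}
Let $f$ be a transcendental entire function with Fej\'er gaps. There are a set $E$ of radii of finite logarithmic measure and numbers $\eta_j\to0$ such that the logarithmic content of
\[
\Big\{z \;\Big|\; |z|\notin E,\quad 2^{j-1}\le\log M(|z|,f)\le2^j,\quad \log|f(z)|<(1-\eta_j)\log M(|z|,f)\Big\}
\]
tends to zero as $j\to\infty$.
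\end{theorem}

We do not claim that these contents are summable, so this is not a statement about the minimum modulus.

All of these results rest on the following substitute for the weak type inequality. It bounds the total cost of a sequence of removals, without bounding the cost of each one.

\begin{lemma}\label{lem:intro}
There is an absolute constant $C$ with the following property. Let $p$ have exponents with $|\lambda_1|\le\dots\le|\lambda_k|$, put $w_j=\max(j,|\lambda_j|)$, and let $0<\delta\le1$. For all $z$ in the unit disc outside a set of content at most $\delta$,
\[
\Big|\prod_{i>j}(\partial-\lambda_i)\,p(z)\Big|\le C^k\,|p(z)|\prod_{i>j}\frac{w_i}{\delta}\qquad\text{for every } 1\le j\le k.
\]
\end{lemma}

\paragraph{Organization}
Section~\ref{sec:prelim} lists the classical facts we use, and Section~\ref{sec:overview} sketches the argument. Lemma~\ref{lem:intro} is proved in Section~\ref{sec:remove} and Theorem~\ref{thm:main} in Section~\ref{sec:plane}. Section~\ref{sec:lacunary} deduces Theorems~\ref{thm:poly} and~\ref{thm:gap}.

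\section{Preliminaries}\label{sec:prelim}

After a translation and a dilation we may take $R=1$. From now on $\Omega$ is either the closed unit disc or the strip $|\Im z|\le1$. In the second case all exponents are assumed to be real. We write $B(a,r)$ for an open disc and $n_q(z,r)$ for the number of zeros of $q$, with multiplicity, within distance $r$ of $z$. The notation $x\lesssim y$ means $x\le Cy$ with $C$ absolute.

If $p$ has exponents $\lambda_1,\dots,\lambda_k$ and $S$ is a nonempty set of indices, then $\prod_{j\notin S}(\partial-\lambda_j)p$ has order $|S|$ and exponents $(\lambda_j)_{j\in S}$. In particular it is not identically zero.

Let $q$ have order $n$ and exponents of modulus at most $w$. Tijdeman~\cite{Tij} proved that $n_q(z,r)\le3(n-1)+4wr$ for all $z$ and $r$. If the exponents are real, then a horizontal strip of height $H$ contains at most $n-1+wH/\pi$ zeros~\cite[Part III, Problem 206.2]{PS}. We use these bounds in the following form.

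\begin{lemma}\label{lem:zeros}
Let $q$ have order at most $w$ and exponents of modulus at most $w$. Then $q$ has at most $11w$ zeros within distance $1$ of $\Omega$, and $n_q(z,r)\le7wr$ for all $z$ and all $r\ge1$.
\end{lemma}

We also need Frostman's lemma~\cite[Chapter 8]{Mat}.

\begin{lemma}\label{lem:frostman}
Every Borel set $X\subset\C$ with $\HH(X)>\delta$ carries a probability measure $\nu$ such that $\nu(B(a,r))\lesssim r/\delta$ for all discs.
\end{lemma}

\section{Proof Overview}\label{sec:overview}

We take two devices from Nazarov~\cite{Naz}: removing an exponent with $\partial-\lambda$, and integrating a rational function over a contour supplied by Cartan's covering argument. The new steps deal with the two obstacles described in the introduction.

\paragraph{The removals in Lemma~\ref{lem:intro}.}
We group the exponents into blocks according to the dyadic size of $w_j/\delta$. Suppose block $b$ has $k_b$ members and scale $L_b$. Let $Q_b$ be the function that remains once all larger blocks have been removed.

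Two quantities govern the cost of removing block $b$ at a point $z$. The first, $Z_b$, is the maximal density of the zeros of $Q_b$ around $z$. It obeys a weak type bound by a covering argument, with no singular integral involved. The second, $D_b$, measures how far $\log|Q_b(z)|$ lies below its natural size at the scale $L_b$. The logarithm of the cost is about
\[
k_b\log\big(Z_b^2\,(1+D_b/k_b)\big).
\]
We have no direct bound on $D_b$. However, $D_b$ is itself controlled by the costs of the blocks $a\le b$, and each removal in block $a$ enters with a discount $2^{a-b}$. The cost grows only logarithmically in $D_a$, so the resulting inequality for $\sum_bD_b$ can be solved. It gives
\[
\sum_bD_b\lesssim\sum_bk_bZ_b^{2/3}.
\]
The right side has mean $O(k)$ with respect to a Frostman measure.

\paragraph{From the removals to Theorem~\ref{thm:main}.}
We write $p(z+\zeta)$ as a contour integral of $e^{s\zeta}(s-\partial)^{-1}p(z)$. To estimate the resolvent at $s$, we should remove the exponents far from $s$ first. The difficulty is to do this for every $s$ with one exceptional set.

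We move the origin to the center of a smallest disc containing a majority of the exponents. A single application of Lemma~\ref{lem:intro} then lets us remove, for every $s$, all exponents outside a small disc near $s$. Each such disc contains at most $k/2$ exponents, and these discs have bounded overlap. We recurse on them, and divide the allowed content in proportion to the numbers of exponents they contain.

\section{Removing the Outer Exponents}\label{sec:remove}

Here is Lemma~\ref{lem:intro} for both choices of $\Omega$.

\begin{lemma}\label{lem:remove}
There is an absolute constant $C_1$ with the following property. Let $p$ have exponents with $|\lambda_1|\le\dots\le|\lambda_k|$, and put
\[
w_j=\max(j,|\lambda_j|),\qquad q_j=\prod_{i>j}(\partial-\lambda_i)\,p.
\]
For any $0<\delta\le1$, the points $z\in\Omega$ at which
\begin{equation}\label{eq:remove}
|q_j(z)|\le C_1^k\,|p(z)|\prod_{i>j}\frac{w_i}{\delta}
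\end{equation}
fails for some $1\le j\le k$ form a set of content at most $\delta$.
\end{lemma}

Note that $q_k=p$, $q_0=0$, and
\begin{equation}\label{eq:ode}
q_j'=\lambda_jq_j+q_{j-1}.
\end{equation}
We begin with a local estimate for general entire functions.

\begin{claim}\label{clm:local}
Let $q$ be entire with $q(z)\ne0$. Let $L>0$, $D\ge0$ and $Z\ge1$ satisfy
\[
|q(z+\zeta)|\le|q(z)|\,e^{D+2L|\zeta|}\ \text{ for all }\zeta,\qquad n_q(z,r)\le ZLr\ \text{ for all } r>0.
\]
Then for any $m\ge1$ and any $\mu_1,\dots,\mu_m$ of modulus at most $L$,
\[
\Big|\prod_{i=1}^m(\partial-\mu_i)\,q(z)\Big|\le\Big(C_0Z^2\big(1+\tfrac Dm\big)L\Big)^m|q(z)|,\qquad C_0=10e^{10}.
\]
\end{claim}

\begin{proof}
Assume $z=0$ and $q(0)=1$. Put $\rho=(D+m)/L$ and $r=m/(ZL)\le\rho$. Let $a_1,\dots,a_N$ be the zeros in $|\zeta|\le4\rho$, in order of increasing modulus. By hypothesis,
\[
|a_l|\ge\frac{l}{ZL},\qquad N\le4Z(D+m).
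\]
Write $q(\zeta)=g(\zeta)\prod_l(1-\zeta/a_l)$. On $|\zeta|=8\rho$ every factor in the product has modulus at least $1$. So $\log|g|\le D+16L\rho\le17L\rho$ on this circle, and hence inside it. Also $g(0)=1$, and $g$ has no zeros in $|\zeta|\le4\rho$. Harnack's inequality for $17L\rho-\log|g|$ gives
\[
\log|g(\zeta)|\le17L\rho\cdot\frac{2|\zeta|}{4\rho+|\zeta|}\le9L|\zeta|\le9m\qquad\text{for }|\zeta|\le r.
\]
On the same disc,
\[
\prod_{l=1}^N\Big|1-\frac{\zeta}{a_l}\Big|\le\prod_{l=1}^N\Big(1+\frac ml\Big)=\binom{N+m}{m}\le\Big(5eZ\big(1+\tfrac Dm\big)\Big)^m.
\]
Thus $|q|\le Y:=\big(5e^{10}Z(1+D/m)\big)^m$ on $|\zeta|\le r$. By Cauchy's estimate, $|q^{(i)}(0)|\le(m/r)^iY=(ZL)^iY$ for $i\le m$. Expanding the operator, we obtain the bound $(ZL+L)^mY\le(2ZL)^mY$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:remove}]
Let $X$ be the set where~\eqref{eq:remove} fails. It is relatively open in $\Omega$. Suppose $\HH(X)>\delta$, and let $\nu$ be the measure given by Lemma~\ref{lem:frostman}. We will find a point of $X$ at which~\eqref{eq:remove} holds.

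Round each $w_j$ up to a power of two. This splits the indices into blocks $(j_{b-1},j_b]$ on which the rounded value is constant, where $0=j_0<j_1<\cdots$. Let $k_b=j_b-j_{b-1}$, let $L_b$ be the rounded value on block $b$ divided by $\delta$, and let $Q_b=q_{j_b}$. Then $\sum_bk_b=k$, and $L_a\le2^{a-b}L_b$ for $a\le b$. The order of $Q_b$ and the moduli of its exponents are at most $\delta L_b$.

\medskip\noindent\emph{The density of zeros.} Define
\[
Z_b(z)=1+\sup_{r>0}\frac{n_{Q_b}(z,r)}{L_br}.
\]
Let $t>8$. By Lemma~\ref{lem:zeros}, every $z\in\Omega$ with $Z_b(z)>t$ is the center of a closed disc of radius $r<1$ that contains more than $(t-1)L_br$ zeros. Vitali's covering lemma gives disjoint discs of this kind whose fivefold enlargements cover all such $z$. These discs contain at most $11\delta L_b$ zeros in total, so their radii add up to at most $11\delta/(t-1)$. Hence $\nu\{Z_b>t\}\lesssim1/t$, and $\int Z_b^{2/3}\,d\nu\lesssim1$. We can therefore fix a point $z\in X$ with
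\begin{equation}\label{eq:point}
\sum_bk_bZ_b(z)^{2/3}\lesssim k.
\end{equation}
Each $Z_b=Z_b(z)$ is finite, so each $Q_b(z)$ is nonzero.

\medskip\noindent\emph{The cost of one block.} Define the finite numbers $D_b\ge0$ by
\[
e^{D_b}=\max_{1\le i\le j_b}\frac{|q_i(z)|}{L_b^{\,j_b-i}\,|Q_b(z)|}.
\]
By~\eqref{eq:ode}, the functions $v_i=q_i/L_b^{j_b-i}$, $i\le j_b$, satisfy $v_i'=\lambda_iv_i+L_bv_{i-1}$ with $v_0=0$. This is a linear system with constant coefficients, whose matrix has norm at most $2L_b$ on $\ell^\infty$. It follows that
\[
|Q_b(z+\zeta)|\le|Q_b(z)|\,e^{D_b+2L_b|\zeta|}\qquad\text{for all }\zeta.
\]
So Claim~\ref{clm:local} applies to every $Q_a$. Put $T_a=C_0Z_a^2(1+D_a/k_a)$. For $1\le m\le k_a$ we have $1+D_a/m\le(k_a/m)(1+D_a/k_a)$, and hence
\begin{equation}\label{eq:block}
|q_{j_a-m}(z)|\le\Big(\frac{k_aT_aL_a}{m}\Big)^m|Q_a(z)|.
\end{equation}

\medskip\noindent\emph{Summing over blocks.} Let $i$ lie in a block $c\le b$, and write
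\[
\frac{|q_i(z)|}{L_b^{\,j_b-i}|Q_b(z)|}=\frac{|q_i(z)|}{L_b^{\,j_c-i}|Q_c(z)|}\prod_{c<a\le b}\frac{|Q_{a-1}(z)|}{L_b^{k_a}|Q_a(z)|}.
\]
By~\eqref{eq:block}, the factor belonging to a block $a\in[c,b]$ is either $1$ or at most $(2^{a-b}T_ak_a/m)^m$ for some $1\le m\le k_a$. For $x>0$, the maximum of $t\log(x/t)$ over $0<t\le1$ is $x/e$ when $x\le e$ and $\log x$ when $x\ge e$. In both cases it is at most $\log(1+x)$. Taking $t=m/k_a$, we get
\[
D_b\le\sum_{a\le b}k_a\log\big(1+2^{a-b}T_a\big).
\]
Now use $\log(1+x)\le4x^{1/4}$ and sum the geometric series in $b$. With absolute constants $C'$ and $C''$, Young's inequality gives
\[
\sum_bD_b\le C'\sum_ak_aZ_a^{1/2}\Big(1+\frac{D_a}{k_a}\Big)^{1/4}\le\frac12\sum_a(k_a+D_a)+C''\sum_ak_aZ_a^{2/3}.
\]
We move $\frac12\sum_aD_a$ to the left and apply~\eqref{eq:point}. This shows that $\sum_bD_b\le C'''k$ with $C'''$ absolute.

Finally, if $j$ lies in block $c$, the definition of the $D_b$ gives
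\[
|q_j(z)|\le e^{D_c}L_c^{\,j_c-j}\prod_{b>c}\big(e^{D_b}L_b^{k_b}\big)\cdot|p(z)|\le e^{C'''k}\,|p(z)|\prod_{i>j}\frac{2w_i}{\delta}.
\]
The constant $C'''$ does not depend on $C_1$. For $C_1=2e^{C'''}$, this contradicts $z\in X$.
\end{proof}

\section{The Inequality in the Plane}\label{sec:plane}

Let $p$ have exponents $\lambda_1,\dots,\lambda_k$. The operator $\partial$ acts on the $k$-dimensional kernel of $\prod_j(\partial-\lambda_j)$ with eigenvalues $\lambda_j$. For any other $s\in\C$, we write $(s-\partial)^{-1}$ for its resolvent on that space.

Call $s$ \emph{normal} if, for every integer $m\ge1$, the disc $B(s,m)$ contains fewer than $m$ exponents, counted with multiplicity. Equivalently, the $m$-th nearest exponent is at distance at least $m$ from $s$. In particular $|s-\lambda_j|\ge1$ for all $j$. A normal point stays normal when some exponents are deleted.

\begin{lemma}\label{lem:resolvent}
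There is an absolute constant $A$ such that for any $p$ of order $k$ and any $0<\delta\le1$, there is a set $X$ with $\HH(X)\le\delta$ and
\[
|(s-\partial)^{-1}p(z)|\le(A/\delta)^{k-1}|p(z)|\qquad\text{for all } z\in\Omega\setminus X\text{ and all normal } s.
\]
\end{lemma}

We first deduce the main theorem. The lemma is proved in Section~\ref{sec:resolvent}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $k=1$ the inequality is an identity, so let $k\ge2$. Consider all discs $B(s,m)$ with $m$ a positive integer that contain at least $m$ exponents. Select among them greedily, each time taking a largest one disjoint from those already selected. The selected discs $B(s_i,m_i)$ satisfy $\sum_im_i\le k$. Every disc of the family meets a selected disc that is at least as large. Thus $U=\bigcup_iB(s_i,2m_i)$ contains every point that is not normal, including all the exponents.

The boundary $\Gamma$ of $U$ consists of finitely many circular arcs, of total length at most $4\pi k$. Every $s\in\Gamma$ is normal and lies within $3k$ of an exponent. Hence $|e^{s\zeta}|\le e^{h(\zeta)+6k}$ for $|\zeta|\le2$. Translation by $\zeta$ is the operator $e^{\zeta\partial}$, so Cauchy's formula gives
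\[
p(z+\zeta)=\frac1{2\pi i}\int_\Gamma e^{s\zeta}\,(s-\partial)^{-1}p(z)\,ds.
\]
For $z$ outside the set $X$ of Lemma~\ref{lem:resolvent}, we conclude that
\[
|p(z+\zeta)|\le2ke^{6k}(A/\delta)^{k-1}e^{h(\zeta)}|p(z)|\le(C/\delta)^{k-1}e^{h(\zeta)}|p(z)|.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:resolvent}}\label{sec:resolvent}

We use induction on $k$, for all $\delta$ at once. If $k=1$, then $(s-\partial)^{-1}p=p/(s-\lambda_1)$ and $X$ can be empty.

Let $k\ge2$. Let $r_0$ be the least radius of a closed disc containing more than $k/2$ exponents, and let $\lambda_*$ be its center. If the exponents are real, we take $\lambda_*$ real. Replacing $p$ by $e^{-\lambda_*z}p$ and $s$ by $s-\lambda_*$ does not change the assertion, so we assume $\lambda_*=0$. Order the exponents by increasing modulus, and let $w_j$ and $q_j$ be as in Lemma~\ref{lem:remove}.

Put $\rho_l=2^l\max(1,r_0)$. Divide the plane into the regions
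\[
G_0=\{|s|\le\rho_0\},\qquad G_l=\{\rho_l/2<|s|\le\rho_l\}\quad(l\ge1).
\]
In each $G_l$ choose a net of $O(1)$ points such that every point of $G_l$ is within $\rho_l/100$ of one of them. For a net point $\sigma\in G_l$, put
\[
S_\sigma=\{j:|\lambda_j-\sigma|\le\rho_l/50\},\qquad k_\sigma=|S_\sigma|,\qquad p_\sigma=\prod_{j\notin S_\sigma}(\partial-\lambda_j)\,p.
\]

\begin{claim}\label{clm:net}
We have $\sum_\sigma k_\sigma\le Kk$ for an absolute constant $K\ge1$. If a net point $\sigma\in G_l$ is within $\rho_l/100$ of a normal point, then $k_\sigma\le k/2$.
\end{claim}

\begin{proof}
If $l\ge1$ and $j\in S_\sigma$, then $0.48\rho_l\le|\lambda_j|\le1.02\rho_l$. So each index lies in $O(1)$ of the sets $S_\sigma$, which proves the first assertion.

For the second there are three cases. If $l\ge2$, then $0.48\rho_l>r_0$, so $S_\sigma$ misses the majority of exponents that lie in $|\lambda|\le r_0$. If $l\le1$ and $r_0\ge1$, then $\rho_l/50<r_0$, and $k_\sigma\le k/2$ by the minimality of $r_0$. If $l\le1$ and $r_0<1$, an exponent with index in $S_\sigma$ would be within $3\rho_l/100<1$ of a normal point, so $S_\sigma$ is empty.
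\end{proof}

Let $X_0$ be the exceptional set of Lemma~\ref{lem:remove} for $p$ and $\delta/2$. For each $\sigma$ with $1\le k_\sigma\le k/2$, let $X_\sigma$ be the set given by the induction hypothesis for $p_\sigma$ and
\[
\delta_\sigma=\frac{\delta k_\sigma}{2Kk}.
\]
By Claim~\ref{clm:net}, the union $X$ of these sets has content at most $\delta$.

Fix $z\in\Omega\setminus X$ and a normal $s\in G_l$. Choose a net point $\sigma\in G_l$ within $\rho_l/100$ of $s$. Let $J$ be the number of exponents of modulus at most $2\rho_l$. Then $J>k/2$ and $S_\sigma\subset\{1,\dots,J\}$. List the exponents with indices outside $S_\sigma$ as $\mu_1,\dots,\mu_n$, where $n=k-k_\sigma$. The list begins with $\lambda_k,\lambda_{k-1},\dots,\lambda_{J+1}$ and continues in any order.

\begin{claim}\label{clm:steps}
There is an absolute constant $C_2$ such that for $0\le t\le n$,
\[
\Big|\prod_{i\le t}(\partial-\mu_i)\,p(z)\Big|\le C_2^k\,\delta^{-t}\,|p(z)|\prod_{i\le t}|s-\mu_i|.
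\]
\end{claim}

\begin{proof}
Let $j>J$. Then $|s|\le|\lambda_j|/2$, so $\lambda_1,\dots,\lambda_j$ all lie within $\frac32|\lambda_j|$ of $s$. Normality gives $j\le\frac32|\lambda_j|$. Therefore
\[
w_j\le\tfrac32|\lambda_j|\le3|s-\lambda_j|.
\]
Since $z\notin X_0$, this proves the claim for $t\le k-J$.

In the same way $J\le3\rho_l$, so $w_j\le3\rho_l$ for $j\le J$. Put $L=6\rho_l/\delta$ and $Y=C_1^k|p(z)|\prod_{j>J}(2w_j/\delta)$. As $z\notin X_0$,
\[
|q_j(z)|\le L^{J-j}\,Y\qquad\text{for } j\le J.
\]
By~\eqref{eq:ode} we have $(\partial-\mu)q_j=(\lambda_j-\mu)q_j+q_{j-1}$. It follows by induction that applying $u$ factors $\partial-\mu$ with $|\mu|\le L$ to $q_J$ produces a combination $\sum_{j\le J}c_jq_j$ with $\sum_j|c_j|L^{J-j}\le(3L)^u$. Its value at $z$ is at most $(3L)^uY$ in modulus. Each $\mu_i$ with $i>k-J$ has $|\mu_i|\le2\rho_l\le L$. It also has $|s-\mu_i|\ge\rho_l/100$, because its index is outside $S_\sigma$. Hence $3L\le1800|s-\mu_i|/\delta$, which proves the claim for $t>k-J$.
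\end{proof}

We now iterate the identity
\[
(s-\partial)^{-1}=\frac1{s-\mu}+(s-\partial)^{-1}\,\frac{\partial-\mu}{s-\mu}
\]
with $\mu=\mu_1,\dots,\mu_n$. This gives
\[
(s-\partial)^{-1}p=\sum_{t=0}^{n-1}\frac{\prod_{i\le t}(\partial-\mu_i)\,p}{\prod_{i\le t+1}(s-\mu_i)}+\frac{(s-\partial)^{-1}p_\sigma}{\prod_{i\le n}(s-\mu_i)}.
\]
By Claim~\ref{clm:steps} and $|s-\mu_{t+1}|\ge1$, the sum over $t$ is at most $kC_2^k\delta^{-(k-1)}|p(z)|$ at the point $z$. If $k_\sigma=0$, the last term vanishes. Otherwise $1\le k_\sigma\le k/2$ by Claim~\ref{clm:net}. Then the induction hypothesis and the case $t=n$ of Claim~\ref{clm:steps} bound the last term by
\[
\Big(\frac{2KkA}{\delta k_\sigma}\Big)^{k_\sigma-1}C_2^k\,\delta^{-(k-k_\sigma)}|p(z)|\le A^{k/2-1}\,e^{2Kk}\,C_2^k\,\delta^{-(k-1)}|p(z)|.
\]
Here we used $A\ge1$ and $(2Kk/k_\sigma)^{k_\sigma}\le e^{2Kk}$. Altogether,
\[
|(s-\partial)^{-1}p(z)|\le C_3^k\,A^{k/2-1}\,\delta^{-(k-1)}|p(z)|,
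\]
where $C_3\ge1$ is absolute and does not depend on $A$. The choice $A=C_3^2$ closes the induction. \qed

\section{Bounds on Lacunary Polynomials and Series}\label{sec:lacunary}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
The function $p(z)=P(e^z)$ has order $k$ and real exponents, so $h(it)=0$ for real $t$. Apply Theorem~\ref{thm:main} to the strip $|\Im z|\le\pi$, with $\delta/\pi$ in place of $\delta$. Outside a set of content at most $\delta$,
\[
M(e^{\Re z},P)=\max_{|t|\le\pi}|p(z+it)|\le(\pi C/\delta)^{k-1}|P(e^z)|.
\]
The projection of that set on the imaginary axis has measure at most $2\delta$, which gives the statement about rays.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Write $f=\sum_{n\ge1}a_nz^{m_n}$ with $a_n\ne0$ and $m_1<m_2<\cdots$. We consider only large $j$, and define $r_j$ by $\log M(r_j,f)=2^j$. By Cauchy's condensation test, $\sum_{j>t}2^j/m_{2^{j-t}}$ converges for each fixed integer $t$. So we can choose integers $t_j\to\infty$ with $t_j\le j/2$, growing so slowly that for $k_j=2^{j-t_j}$ the numbers
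\[
\eps_j=\frac{2^{j+1}}{m_{k_j}}+2^{-j}
\]
are summable. Then $E=\bigcup_j[e^{-\eps_j}r_j,r_j]$ has finite logarithmic measure.

Let $P_j$ be the sum of the first $k_j$ terms of $f$. Suppose $r_{j-1}\le|z|\le r_j$ and $|z|\notin E$. By Cauchy's estimate on the circle of radius $r_j$,
\[
|f(z)-P_j(z)|\le\sum_{n>k_j}e^{2^j-\eps_jm_n}\le e^{-2^j}\sum_{m\ge0}e^{-2^{-j}m}\le1.
\]
Apply Theorem~\ref{thm:poly} to $P_j$ with $\delta=e^{-t_j}$. Outside a set of logarithmic content at most $e^{-t_j}$, every such $z$ satisfies
\[
|f(z)|\ge e^{-k_j(t_j+\log C)}\big(M(|z|,f)-1\big)-1.
\]
Since $k_j(t_j+\log C)=o(2^j)$ and $\log M(|z|,f)\ge2^{j-1}$, the right side is $M(|z|,f)^{1-o(1)}$, uniformly in $z$.
\end{proof}

\appendix

\section{Sharpness of Theorem~\ref{thm:main}}\label{app}

\paragraph{The power $k-1$.}
Take $p(z)=z^{k-1}$ on the unit disc, so that $h=0$, and let $\delta<1/2$. A set of content at most $\delta$ misses some point $z$ with $|z|\le2\delta$. At that point $|p(1)|\ge(2\delta)^{-(k-1)}|p(z)|$.

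\paragraph{The dimension.}
Fix $0<\alpha<1$ and $0<\eta<1$, and take $p(z)=e^{2\pi iNz}-1$, which has order $2$. Let $F$ be the set of $x\in[0,1]$ within $\eta/N$ of a multiple of $1/N$. Then $|p|\le2\pi\eta$ on $F$, while $\max_{[0,1]}|p|=2$ and $h=0$ on the real line. So any exceptional set for an inequality with constant smaller than $1/(\pi\eta)$ must contain $F$.

The normalized length $\nu$ on $F$ satisfies
\[
\nu(B(a,r))\lesssim\min(r/\eta,\,1/N)\ \text{ for } r\le1/N,\qquad \nu(B(a,r))\lesssim\min(r,1)\ \text{ for } r\ge1/N.
\]
Once $N^{1-\alpha}\ge\eta^{-\alpha}$, this gives $\nu(B(a,r))\lesssim r^\alpha$ for all $r$. Every cover of $F$ by discs then has $\sum_ir_i^\alpha\gtrsim1$. Since $\eta$ is arbitrary, no bound independent of the exponents can hold outside discs with small $\sum_ir_i^\alpha$, even for $k=2$.

\end{document}
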